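\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{{\bf R}}
\newcommand{\D}{{\cal D}}
\newcommand{\F}{{\cal F}_M}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\begin{document}

\title{Dispersive estimates in dimension two for magnetic fields of finite total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $L^1\to L^\infty$ estimates for the Schr\"odinger and the wave groups in the plane, at all frequencies, for every magnetic field which is a finite measure. No smallness, regularity or spectral assumption is made, and the constants depend only on the total variation of the field. At high frequency one may add any potential of Moulin's class.
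\end{abstract}

\section{Introduction and statement of results}

In this paper we show that the Schr\"odinger and the wave groups in the plane keep their free rates of decay in any magnetic field of finite total variation. Our starting point is the work of Moulin \cite{M}. He asked how large a class of perturbations of $-\Delta$ on $L^2(\R^2)$ is compatible with the dispersive estimates, and proved that at high frequency one may add any real potential $V$ with
$$C(V):=\sup_{y\in\R^2}\int\frac{|V(x)|\,dx}{|x-y|^{1/2}}<\infty.\eqno(1.1)$$
We take up this question for magnetic perturbations, at all frequencies. Let $B$ be a finite signed measure on $\R^2$ with total variation $\|B\|$, and set
$$A(x)=\frac1{2\pi}\int\frac{(x-z)^\perp}{|x-z|^2}\,dB(z),\qquad P=\nabla-iA.\eqno(1.2)$$
Then ${\rm curl}\,A=B$ and $A\in L^p_{loc}$ for $p<2$. Let $G=-P^2$ be the self-adjoint operator associated with the form $\|Pu\|^2_{L^2}$ on ${\cal Q}=\{u\in L^2\cap L^3:Pu\in L^2\}$ (see Lemma 2.3). For regular $B$ this is the usual magnetic Laplacian. For a finite sum of point masses it is the Friedrichs realization of the Aharonov--Bohm operator with several solenoids. Our main result is the following

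\begin{Theorem} Let $M>0$ and $\psi\in C_0^\infty((0,\infty))$. For every $B$ with $\|B\|\le M$ and all $t\neq0$, $h>0$, we have
$$\left\|e^{itG}\right\|_{L^1\to L^\infty}\le C_M|t|^{-1},\eqno(1.3)$$
$$\left\|e^{it\sqrt G}\psi(h^2G)\right\|_{L^1\to L^\infty}\le C_{M,\psi}h^{-3/2}|t|^{-1/2}.\eqno(1.4)$$
\end{Theorem}

In particular the spectrum of $G$ is purely absolutely continuous and, by \cite{KT}, $e^{itG}$ satisfies all the Strichartz estimates of the free group. The class of fields is invariant under translations and dilations, and $L^1$ is the only Lebesgue norm of $B$ that can control the constant. Indeed, if $B$ is radial and equals $1$ on a disc whose radius tends to infinity, then $G$ converges in the strong resolvent sense to the Landau Hamiltonian, which has eigenvalues. Hence $C_M\to\infty$ as $M\to\infty$. A dilation does not change the best constant in (1.3), while it makes $\|B\|_{L^p}$ as small as we wish if $p\ne1$.

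For electric potentials in dimension two, the analogue of (1.3) is proved in \cite{S} when zero is a regular point, zero energy obstructions are treated in \cite{EG}, and the wave equation in \cite{B}. In dimension three a scaling invariant class of potentials is reached in \cite{RS} (small potentials) and \cite{BG} (large ones, under a spectral assumption). For magnetic potentials, Strichartz estimates in dimensions $n\ge3$ are obtained in \cite{EGS}, \cite{DFVV}, and an $L^1\to L^\infty$ estimate in dimension three in \cite{BK}, under decay and regularity assumptions on $A$. In the plane $A$ decays only like $|x|^{-1}$ when the total flux is not zero. The results closest to ours are those of \cite{F1}, \cite{F2} for the Schr\"odinger group and \cite{FZZ} for the wave group. They concern one Aharonov--Bohm solenoid and other homogeneous potentials, for which the variables separate. For regular fields, decay in weighted $L^2$ spaces is proved in \cite{Ko}. For several solenoids, a series for the Green function is given in \cite{St} and the wave trace is studied in \cite{Y}. We know of no published proof of (1.3) for two solenoids, or for a general $B\in C_0^\infty$.

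Our second result extends to all these fields the $L^1\to L^\infty$ estimates of \cite{M}, which are the case $B=0$. Fix $\chi_1\in C^\infty(\R)$ vanishing on $(-\infty,1]$ and equal to $1$ on $[2,\infty)$, and put $\chi_a=\chi_1(\cdot/a)$.

\begin{Theorem} Let $\|B\|\le M$, let $V$ satisfy (1.1), and let $G_V$ be the form sum $G+V$. There is a constant $C_M$ such that for $a>C_MC(V)^4$, $\epsilon>0$ and $t\ne0$,
$$\left\|e^{itG_V}\chi_a(G_V)\right\|_{L^1\to L^\infty}\le C_M|t|^{-1},\eqno(1.5)$$
$$\left\|e^{it\sqrt{G_V}}G_V^{-3/4-\epsilon}\chi_a(G_V)\right\|_{L^1\to L^\infty}\le C_{M,\epsilon}a^{-\epsilon}|t|^{-1/2}.\eqno(1.6)$$
\end{Theorem}

The key point is a bound for the kernel of $R(\lambda)=(G-\lambda^2)^{-1}$ in the whole upper half-plane:
$$|R(x,y;\lambda)|\le C_M\left(|\lambda||x-y|\right)^{-1/2}e^{-|x-y|\,{\rm Im}\,\lambda}.\eqno(1.7)$$
To prove it we make no expansion in powers of $A$. We show that the kernel satisfies Bessel's equation in $\lambda$ with a right-hand side which is quadratic in $R$ and involves only $B$. We integrate this equation from the imaginary axis, where (1.7) is the diamagnetic inequality, to the real axis. This gives (1.7) for fields of any size, provided they have little mass on each disc of a certain radius. A general field differs from such a field on a bounded number of discs, and these are handled by means of a Carleman estimate adapted to $|B|$. The last step uses compactness, so $C_M$ is not explicit.

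Several ideas are borrowed. The equation for the kernel comes from the scaling and Lorentz vector fields of \cite{Kl}, and for point fluxes it is akin to the deformation equations of \cite{SMJ}. Integrating a differential inequality towards the real axis goes back to \cite{Mo}. Writing a force as the divergence of a stress tensor is familiar from the study of vortex sheets \cite{De}, and the corrector of Section 5 is in the spirit of \cite{CM}. Morawetz weights obtained by convolution appear in \cite{CK}, and Section 6 follows the usual strategy for excluding positive eigenvalues \cite{FH}, \cite{KoT}. As in \cite{M}, the Schr\"odinger estimates are deduced from weighted $L^1$ bounds in time for the wave kernel.

\section{Proof of Theorem 1.1}

Let $\F$ be the set of real $B\in C_0^\infty(\R^2)$ with $\|B\|\le M$. We work with such fields until Lemma 2.3. We write $\jp s=1+|s|$, and $\D(x,t)$ for the disc of centre $x$ and radius $t$. In Sections 2 and 3 the constants in $\lesssim$ depend only on $M$ and on the cutoff functions. Recall the diamagnetic inequalities \cite{Si}
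$$|\nabla|u||\le|Pu|,\qquad|R(x,y;i\tau)|\le(2\pi)^{-1}{\rm K}_0(\tau|x-y|),\quad\tau>0,\eqno(2.1)$$
where ${\rm K}_0$ is the Macdonald function. Given $x\neq y$, set
$$r=|x-y|,\qquad\sigma(z)=|x-z|+|z-y|-r,\qquad f(\lambda)=f(x,y;\lambda)=e^{-i\lambda r}R(x,y;\lambda).$$
Let $\mu$ be the image of $|B(z)|dz$ under $\sigma$, plus a unit mass at $0$. It is a measure on $[0,\infty)$ of mass at most $M+1$. We will derive Theorem 1.1 from the following

\begin{prop} Let $B\in\F$. At the points $\lambda(\theta)=1-\theta+i\theta$ we have
$$|f|\lesssim r^{-1/2},\qquad|f'|\lesssim(1-\theta)^{-1/2},\qquad0<\theta<1,\eqno(2.2)$$
$$|f^{(j)}|\lesssim\int e^{-\theta\sigma}\jp\sigma^{1/2}\jp{\sigma+r}^{j-3/2}d\mu(\sigma),\qquad j=1,2,\quad0<\theta\le1/2.\eqno(2.3)$$
\end{prop}

The field $B_h(x)=h^2B(hx)$ is again in $\F$, and $R_B(x,y;\lambda/h)=R_{B_h}(x/h,y/h;\lambda)$. Moreover $R(\lambda)^*=R(-\bar\lambda)$. Hence (2.2) implies (1.7), and (2.3) holds with $\theta={\rm Im}\,\lambda$ whenever $0<{\rm Im}\,\lambda\le|{\rm Re}\,\lambda|$ and $|\lambda|$ stays in a compact subset of $(0,\infty)$. In particular the kernel extends continuously to real $\lambda\ne0$.

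Put $g(\lambda)=R(x,y;\lambda)$ if $r\ge1$, and $g(\lambda)=R(x,y;\lambda)-R(x,y;i)$ if $r<1$. In the second case $g$ is bounded in the region just described, as one sees by integrating $\partial_\lambda R=e^{i\lambda r}(f'+irf)$ from $i$. Since $r|R(x,y;i)|\lesssim1$, in both cases $e^{-i\lambda r}g$ is $O(\jp r^{-1/2})$ and satisfies (2.3). Write
$$\widehat g(s)=\int_\R e^{-is\lambda}\psi(\lambda^2)g(\lambda)d\lambda,\qquad E(\Lambda)=\int\frac{(\Lambda\jp\sigma)^{1/2}}{\Lambda+\jp\sigma}\,d\mu(\sigma).$$

\begin{lemma} We have
$$\int_{\Lambda\le|s-r|\le2\Lambda}|\widehat g(s)|ds\lesssim(\Lambda+r)^{-1/2}E(\Lambda),\qquad\Lambda\ge1,\eqno(2.4)$$
$$\int(1+r+|s|)^{1/2}|\widehat g(s)|ds\lesssim1.\eqno(2.5)$$
\end{lemma}

{\it Proof.} In this proof $f$ stands for $e^{-i\lambda r}g$. By Plancherel's theorem, the left-hand side of (2.4) is $\lesssim\Lambda^{1/2}X$ for any smooth $F$, where
$$X=\|f-F\|_{L^\infty}+\Lambda^{-j}\|F\|_{C^j}$$
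and the norms are taken on the support of $\psi(\lambda^2)$. Let $\eta=c/\Lambda$ with $c>0$ small. If $\Lambda\le r$, take $j=1$ and $F=f(\cdot+i\eta)$. Then $|f-F|\le\int_0^\eta|f'(\cdot+i\theta)|d\theta$, and (2.3) gives
$$X\lesssim r^{-1/2}\int\jp\sigma^{1/2}(\Lambda+\jp\sigma)^{-1}d\mu.$$
If $\Lambda\ge r$, take $j=2$ and $F=2f(\cdot+i\eta)-f(\cdot+2i\eta)$. Then $|f-F|\le\int_0^{2\eta}\theta|f''(\cdot+i\theta)|d\theta$, and
$$X\lesssim\int\jp\sigma^{1/2}\jp{\sigma+r}^{1/2}(\Lambda+\jp\sigma)^{-2}d\mu.$$
In both cases (2.4) follows. To get (2.5), sum over dyadic $\Lambda$ and use $|\widehat g|\lesssim\jp r^{-1/2}$ for $|s-r|\le1$.
\eproof

By Stone's formula, for smooth $\phi$ the kernel of $\phi(\sqrt G)\psi(G)$ equals
$$\frac1{\pi i}\int_\R\phi(|\lambda|)\psi(\lambda^2)g(\lambda)\lambda\,d\lambda=\int\widehat g(s)\zeta(s)ds,\qquad\zeta(s)=\frac1{2\pi^2i}\int_\R e^{is\lambda}\phi(|\lambda|)\psi_1(\lambda^2)\lambda\,d\lambda,\eqno(2.6)$$
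where $\psi_1\in C_0^\infty((0,\infty))$ equals $1$ on ${\rm supp}\,\psi$. The constant $R(x,y;i)$ does not contribute, by parity. For $\phi(\lambda)=e^{it\lambda}$ we have $|\zeta(s)|\lesssim\jp{|t|-|s|}^{-2}\lesssim\jp t^{-1/2}\jp s^{1/2}$. So (2.5) gives (1.4) for $h=1$, and then for all $h$ by scaling.

For $\phi(\lambda)=e^{it\lambda^2}$ we have $|\zeta|\lesssim1$ and, when $|t|\ge1$,
$$|\zeta(s)|\lesssim|t|^{-1/2}\ \mbox{ if }\ c|t|\le|s|\le|t|/c,\qquad|\zeta(s)|\lesssim|t|^{-2}\ \mbox{ otherwise},\eqno(2.7)$$
with some $c>0$. Let $K_h$ be the kernel of $e^{itG}\psi(h^2G)$. By (2.5), $|K_1|\lesssim1$. For $|t|\ge1$, use (2.5) if $r\ge c|t|/2$, and (2.4) with $\Lambda\approx|t|$ otherwise. Since $E(|t|)\gtrsim|t|^{-1/2}$, we find
$$|tK_1|\lesssim E(|t|)+(|t|/r)^{1/2}{\bf 1}_{r\ge c|t|/2}.$$
After scaling, $|K_h|\lesssim h^{-2}$, and for $h^2\le|t|$,
$$|tK_h|\lesssim\frac h{|t|^{1/2}}+\int\min\left(\frac{h\sigma}{|t|},\frac{|t|}{h\sigma}\right)^{1/2}d\mu(\sigma)+\left(\frac{|t|}{hr}\right)^{1/2}{\bf 1}_{hr\ge c|t|/2}.$$
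Summing geometric series we obtain, for every $h_0>0$,
$$\sum_{h\in h_02^{\bf Z}}|K_h(t,x,y)|\lesssim|t|^{-1}.\eqno(2.8)$$
Take $\psi=\chi_1-\chi_4$. As zero is not an eigenvalue of $G$ by (2.1), we have $\sum_h\psi(h^2G)=1$ strongly, and (1.3) follows for $B\in\F$. Bounds from $L^1$ to $L^\infty$ are preserved under strong limits in $L^2$, so the general case is a consequence of the following

\begin{lemma} Let $\|B\|\le M$. The form defining $G$ is closed and densely defined, and there are $B_j\in\F$ such that the corresponding operators $G_j$ converge to $G$ in the strong resolvent sense.
\end{lemma}

{\it Proof.} Elements of ${\cal Q}$ are in $W^{1,1}_{loc}$ and satisfy $|\nabla|u||\le|Pu|$. So the form norm controls the $L^3$ norm and the form is closed. By truncation, the bounded compactly supported elements of ${\cal Q}$ form a core. Let $B_j$ be a radial mollification of $B$ at scale $1/j$, cut off smoothly at $|x|\approx j$. Then $A_j\to A$ in $L^{3/2}_{loc}$.

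Let $u$ be bounded and supported in $\D(0,N)$. Denote by $\varphi_\pm$ the Green potentials in $\D(0,N+3)$ of the restrictions of $B_\pm$ to $\D(0,N+2)$, and by $\varphi^j_\pm$ those of their mollifications. Then $\varphi_\pm^j\le\varphi_\pm$ and $\varphi^j_\pm\to\varphi_\pm$ in $L^1$. On $\D(0,N)$ the fields $A_j-\nabla^\perp(\varphi^j_--\varphi^j_+)$ converge uniformly to $A-\nabla^\perp(\varphi_--\varphi_+)$. For $\tau>0$, integration by parts gives $\|\nabla\min(\varphi^j_\pm,\tau)\|_{L^2}^2\le\tau M$. Thus $\min(\varphi^j_\pm,\tau)$ converges weakly in $H^1_0$ to $\min(\varphi_\pm,\tau)$. It is superharmonic and lies below its limit, so its Dirichlet norm does not exceed that of the limit. The convergence is therefore strong.

Put $\eta=(1-(\varphi_++\varphi_-)/\tau)_+$. We have just shown that $A_j\eta u\to A\eta u$ in $L^2$. Also $\|\nabla\eta\|^2_{L^2}\le4M/\tau$, and $\eta\to1$ almost everywhere as $\tau\to\infty$. Taking $u\in C_0^\infty$ we see that ${\cal Q}$ is dense. Taking $u\in{\cal Q}$ we see that the functions $v=\eta u$ form a core on which $P_jv\to Pv$ in $L^2$.

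Now let $u_j=(G_j+1)^{-1}\phi$. Along a subsequence, $u_j$ converges weakly in $L^2\cap L^3$ to some $u\in{\cal Q}$, and $P_ju_j$ converges weakly to $Pu$. Testing against the above core gives $u=(G+1)^{-1}\phi$. Finally $\|u_j\|^2+\|P_ju_j\|^2=\jp{\phi,u_j}\to\|u\|^2+\|Pu\|^2$, so $u_j\to u$ strongly.
\eproof

\section{Proof of Theorem 1.2}

By (1.1) and (2.1), $V$ is form bounded with respect to $G$ with relative bound zero, and $G_V$ is the strong resolvent limit of the operators with truncated potentials. In view of Lemma 2.3 we may thus assume that $V$ is bounded and $B\in\F$. Write $\chi_a=\sum\psi(h^2\,\cdot)$, where $\psi=\chi_1-\chi_4$ and $h=2^{-j}a^{-1/2}$, $j\ge0$. Then (1.5) and (1.6) follow by summation from (2.8), (1.4) and the next proposition, the latter two being applied with $s^{-3/4-\epsilon}\psi(s)$ in the case of (1.6).

\begin{prop} There is $c>0$, depending only on $M$ and ${\rm supp}\,\psi$, such that for $h^{1/2}C(V)\le c$,
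$$\left\|e^{itG_V}\psi(h^2G_V)-e^{itG}\psi(h^2G)\right\|_{L^1\to L^\infty}\lesssim C(V)h^{1/2}|t|^{-1},$$
$$\left\|e^{it\sqrt{G_V}}\psi(h^2G_V)-e^{it\sqrt G}\psi(h^2G)\right\|_{L^1\to L^\infty}\lesssim C(V)h^{-1}|t|^{-1/2}.$$
\end{prop}

{\it Proof.} Scaling replaces $C(V)$ by $h^{1/2}C(V)$, so we may take $h=1$. By (1.7) and Schur's test, $\||V|^{1/2}R(\lambda)|V|^{1/2}\|_{L^2\to L^2}\lesssim C(V)$ for $|\lambda|\approx1$. Hence the resolvent of $G_V$ equals $\sum_{j\ge0}R(-VR)^j$ there.

For a function of $\lambda\in\R$, let $\|\cdot\|_0$ and $\|\cdot\|_1$ be the norms of its Fourier transform in $L^1(ds)$ and $L^1(\jp s^{1/2}ds)$. Put $w(r)=\min(r^{-1/4},r^{-1/2})$. By (2.5) and (2.1),
$$\|\psi_1(\lambda^2)R(x,y)\|_0\lesssim w(r),\qquad\|\psi_1(\lambda^2)R(x,y)\|_1\lesssim1+w(r).$$
The norm $\|\cdot\|_1$ of a product is bounded by a sum of products in which one factor is measured in $\|\cdot\|_1$ and the others in $\|\cdot\|_0$. By (1.1) and the Cauchy--Schwarz inequality,
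$$\int|V(z)|w(|x-z|)\big(1+w(|z-y|)\big)dz\lesssim C(V).$$
Integrating in the $j$ intermediate points one at a time, we get
$$\|\psi(\lambda^2)[R(VR)^j](x,y)\|_1\lesssim(j+1)(C\,C(V))^j,\qquad j\ge1.$$
The sum over $j\ge1$ is $O(C(V))$ if $c$ is small. It remains to use (2.6) together with $|\zeta(s)|\lesssim|t|^{-1}\jp s^{1/2}$ for the Schr\"odinger group and $|\zeta(s)|\lesssim|t|^{-1/2}\jp s^{1/2}$ for the wave group.
\eproof

\section{Proof of Proposition 2.1}

From now on $A$ is smooth. Caccioppoli's inequality and (2.1) bound the $L^2$ norm of $Pu$ and the $L^q$ norms of $u$, $q<\infty$, on a disc by the $L^2$ norms of $u$ and $Gu$ on a larger disc, with constants independent of $A$. We call these the local estimates. We will also use the identity
$$R(\lambda)=R(2i)+(\lambda^2+4)R(2i)^2+(\lambda^2+4)^2R(2i)R(\lambda)R(2i).\eqno(4.1)$$
Let $\gamma(x,y)$ be the norm of ${\bf 1}_{\D(x,1)}R(\lambda){\bf 1}_{\D(y,1)}$ on $L^2$. Finite speed of propagation gives $\gamma=O(\jp re^{-r{\rm Im}\,\lambda})$. By (4.1), (2.1) and Cauchy's estimates, the kernel of $R(\lambda)-R(2i)$ and its derivatives in $\lambda$ are $O(e^{-r({\rm Im}\,\lambda-\varepsilon)})$ for every $\varepsilon>0$, locally uniformly for $0<{\rm Im}\,\lambda<2$. We refer to this as the a priori bound.

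For a vector field $Y$ put $b_Y=B(Y_2,-Y_1)$, $L_Y=P\cdot b_Y+b_Y\cdot P$, and
$$I(Y;u,v)=\jp{L_Yu,v}=\int b_Y\cdot\left(\bar v\,Pu-u\,\overline{Pv}\right)dz.$$
Let $Y\in C^1_0$ and $u,v\in H^2_{loc}$. Integrating by parts and using $[P_1,P_2]=-iB$, we find
$$iI(Y;u,v)=\int\left(Gu\;Y\cdot\overline{Pv}+\overline{Gv}\;Y\cdot Pu-T_Y(Pu,\overline{Pv})\right)dz,\eqno(4.2)$$
where $T_Y(\xi,\eta)=\sum_{j,l}\partial_jY_l(\xi_j\eta_l+\xi_l\eta_j)-({\rm div}\,Y)\,\xi\cdot\eta$. The next lemma, proved in Section 5, shows that $I$ is bounded linearly by the mass of $B$.

\begin{lemma} Let $\D$ be a disc of radius $2$ and $m=\int_\D|B|$. Let $Y$ be supported in the concentric unit disc, with $\|Y\|_{C^1}\le1$, and let $u,v\in H^2(\D)$. Put $[u]=\|u\|_{L^2(\D)}+\|Gu\|_{L^3(\D)}$. Then, with absolute constants,
$$|I(Y;u,v)|\lesssim m[u][v].\eqno(4.3)$$
If $m\le1$ we also have, for every $\phi\in L^3(\D)$,
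$$|I(Y;u,u)|\lesssim m\left(\|u\|^2_{L^2(\D)}+\|\phi\|^2_{L^3(\D)}\right)+\|Gu-\phi\|^2_{L^2(\D)}.\eqno(4.4)$$
\end{lemma}

In the rest of this section $\lambda=\lambda(\theta)$ and $d\nu=|B|dz$. Define
$$n(x,y)=1+\sup|x'-y'|^{1/2}|f(x',y';\lambda)|,\qquad p(x,y)=\sup|f'(x',y';\lambda)|,$$
where the suprema are over $|x'-x|\le5$, $|y'-y|\le5$.

\begin{lemma} The function $Q=f''+2irf'$ satisfies, with an absolute constant,
$$|Q|\lesssim\jp r^{1/2}n(x,y)+p(x,y)$$
$$+\int e^{-\theta\sigma}\jp{\sigma+r}^{1/2}\left(\jp\sigma^{1/2}n(x,z)n(z,y)+n(x,z)p(z,y)+p(x,z)n(z,y)\right)d\nu(z).\eqno(4.5)$$
\end{lemma}

{\it Proof.} Let $u(z)=R(z,y;\lambda)$ and $u'=\partial_\lambda u$. Thus $(G-\lambda^2)u=\delta_y$ and $(G-\lambda^2)u'=2\lambda u$. For $X(z)=\alpha z+e$, with $\alpha\in\R$ and $e\in\R^2$, we have
$$[G,X\cdot P]=2\alpha G+iL_X,\qquad[G,e\cdot z]=-2e\cdot P.$$
Taking $y=0$ for a moment, we deduce
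$$z\cdot Pu-\lambda u'=iRL_zu,\qquad e\cdot Pu'+\lambda(e\cdot z)u=iRL_eu'.$$
Indeed, in each identity both sides are in $L^2$, by the a priori bound, and have the same image under $G-\lambda^2$. Differentiate the first identity in $\lambda$, subtract the second with $e=x$, and evaluate at $z=x$. With $g=R(x,y;\lambda)$, $v=\overline{R(x,\cdot\,;\lambda)}$ and $v'=\overline{\partial_\lambda R(x,\cdot\,;\lambda)}$, the result is
$$\lambda g''+g'+\lambda r^2g=-iI(z-y;u,v')-iI(z-x;u',v).\eqno(4.6)$$
The left-hand side equals $e^{i\lambda r}(\lambda Q+f'+irf)$. So it suffices to bound the right-hand side by $e^{-\theta r}$ times that of (4.5).

Insert a partition of unity $\phi_c$, $c\in{\bf Z}^2$, with $\phi_c$ supported in $\D(c,1)$. Fix $c$ and let $\D=\D(c,2)$, $m=\nu(\D)$, $r_1=|x-c|$, $r_2=|c-y|$. Let $n_1,p_1$ and $n_2,p_2$ be the infima over $z\in\D$ of $n,p$ at $(x,z)$ and at $(z,y)$ respectively. From the equations for $u$ and $u'$ we get
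$$[u']\lesssim e^{-\theta r_2}\left(\jp{r_2}^{1/2}n_2+p_2\right),$$
$$[u]\lesssim e^{-\theta r_2}r_2^{-1/2}n_2,\qquad[u'-ir_2u]\lesssim e^{-\theta r_2}(n_2+p_2)\qquad\mbox{if }r_2>3,$$
and likewise for $v'$, $v$ and $v'+ir_1v$.

Suppose $r_1,r_2>3$. The contribution of $\phi_c$ to the sum of the two forms in (4.6) is
$$iI(\phi_cX;u,v)+I(\phi_c(z-y);u,v'+ir_1v)+I(\phi_c(z-x);u'-ir_2u,v),$$
where $X(z)=r_1(z-y)+r_2(z-x)$. We have $|\nabla X|\lesssim r_1+r_2$ and
$$|X(c)|^2=r_1r_2\left((r_1+r_2)^2-r^2\right)=r_1r_2\,\sigma(c)(\sigma(c)+2r).$$
By (4.3) this contribution is therefore bounded by a constant times
$$me^{-\theta(r+\sigma(c))}\jp{\sigma(c)+r}^{1/2}\left(\jp{\sigma(c)}^{1/2}n_1n_2+n_1p_2+p_1n_2\right).\eqno(4.7)$$

There remain a bounded number of cells with $r_1\le3$ or $r_2\le3$. By symmetry it is enough to consider $I(Y;u,v')$ with $Y=\phi_c(z-y)$. If $r_2>3$, it is bounded by (4.7), again by (4.3). If $r_2\le3$, put $u_0=R(\cdot,y;i)$. Since $G(u-u_0)=\lambda^2u+u_0$, we have $[u-u_0]\lesssim n_2$, and $I(Y;u-u_0,v')$ is bounded by (4.7). To $u_0$ we apply (4.2), with $Gu_0$ replaced by $-u_0$. This is legitimate because $Y(y)=0$ and $Pu_0=O(|z-y|^{-1})$. Now $T_Y$ vanishes when $\nabla Y$ is a multiple of the identity, so $|T_Y(\xi,\eta)|\lesssim|z-y||\xi||\eta|$. By Caccioppoli's inequality and (2.1), $\||z-y|Pu_0\|_{L^2(\D)}\lesssim1$. Hence
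$$|I(Y;u_0,v')|\lesssim[v']\lesssim e^{-\theta r}\left(\jp r^{1/2}n(x,y)+p(x,y)\right).$$
Summing over $c$ gives (4.5).
\eproof

By (2.1) and $\partial_\lambda R=2\lambda R^2$, we have $|f(i)|\lesssim r^{-1/2}$ and $|f'(i)|\lesssim\jp r^{1/2}$. Integrating $(e^{2i\lambda r}f')'=e^{2i\lambda r}Q$ from $i$ to $\lambda(\theta)$, and then integrating once more, we obtain with absolute constants
$$|f'(\lambda(\theta))|\lesssim\jp r^{1/2}e^{-2r(1-\theta)}+\int_\theta^1e^{-2r(\tau-\theta)}|Q(\lambda(\tau))|d\tau,\eqno(4.8)$$
$$|f(\lambda(\theta))|\lesssim r^{-1/2}+\int_\theta^1\min(\tau,1/r)|Q(\lambda(\tau))|d\tau.\eqno(4.9)$$
The first term in (4.8) is $O((1-\theta)^{-1/2})$. We say that $B$ is {\it $K$-good} if $|f(x,y;\lambda(\theta))|\le Kr^{-1/2}$ for all $x\ne y$ and $0<\theta<1$.

\begin{lemma} If $B\in\F$ is $K$-good, then (2.2) and (2.3) hold with constants depending only on $M$ and $K$.
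\end{lemma}

{\it Proof.} Let $\varepsilon>0$ and $p_\varepsilon(\theta)=\sup_{x,y}e^{-\varepsilon r}|f'|$. This is bounded for $2\varepsilon\le\theta\le1$ by the a priori bound. As $|x-z|,|z-y|\le r+\sigma$, (4.5) gives for such $\theta$
$$e^{-\varepsilon r}|Q|\lesssim\int\jp{\sigma+r}^{1/2}\left(e^{-\theta\sigma}\jp\sigma^{1/2}+e^{-\theta\sigma/2}p_\varepsilon(\theta)\right)d\mu(\sigma).$$
Inserting this in (4.8) we find
$$p_\varepsilon(\theta)\lesssim(1-\theta)^{-1/2}+\int_\theta^1(\tau-\theta)^{-1/2}p_\varepsilon(\tau)d\tau.$$
By Gronwall's lemma for weakly singular kernels, $p_\varepsilon\lesssim(1-\theta)^{-1/2}$ uniformly in $\varepsilon$. This proves (2.2). Going back to (4.5),
$$|Q|\lesssim(1-\theta)^{-1/2}\int e^{-\theta\sigma}\jp\sigma^{1/2}\jp{\sigma+r}^{1/2}d\mu(\sigma).$$
Now (4.8) gives (2.3) for $j=1$, and $f''=Q-2irf'$ gives it for $j=2$.
\eproof

It remains to show that every $B\in\F$ is $K$-good with $K=K(M)$. We begin with diffuse fields.

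\begin{lemma} For every $M$ there are $D,\delta,K_*>0$ with the following property. If $B\in\F$ and $\nu(\D(x,D))\le\delta$ for all $x$, then $B$ is $K_*$-good.
\end{lemma}

{\it Proof.} We use a weight which measures the mass lying between $x$ and $y$. Let
$$\varrho(x)=\int(D^2+|x-w|^2)^{1/2}d\nu(w),\qquad\kappa(x,y)=(\nabla\varrho(x)-\nabla\varrho(y))\cdot e,\qquad e=\frac{x-y}r.$$
The function $\varrho$ is convex, with $|\nabla\varrho|\le M$ and $|\varrho''|\le M/D$. Hence $0\le\kappa\le2M$, and $\kappa$ is Lipschitz with constant $O(M/D)$. Write $\kappa_1=\kappa(x,z)$ and $\kappa_2=\kappa(z,y)$. Let $r_1,r_2$ and $e_1,e_2$ be the lengths and the directions of $x-z$ and $z-y$. From $\sum r_j(1-e_j\cdot e)=\sigma$ we get $r_j|e_j-e|^2\le2\sigma$. The increments of $\nabla\varrho$ along these two segments are at most $M(2r_j/D)^{1/2}$. Therefore
$$\kappa_1+\kappa_2\le\kappa(x,y)+4M(\sigma/D)^{1/2}.\eqno(4.10)$$
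Next we claim that for $D\ge8\Sigma$,
$$\nu\{z:\sigma\le\Sigma,\ \kappa_j\le\delta\}\le4\delta,\qquad j=1,2.\eqno(4.11)$$
Take $j=2$. Let $Z$ be the part of this set where $|z-y|\ge D$, and let $z\in Z$ be farthest from $y$. We have
$$\delta\ge\kappa(z,y)=\int\left(\frac{(z-w)\cdot e_2}{(D^2+|z-w|^2)^{1/2}}+\frac{(w-y)\cdot e_2}{(D^2+|w-y|^2)^{1/2}}\right)d\nu(w).$$
The integrand is nonnegative by convexity. For $w\in Z$ its first term is nonnegative. Its second term is then at least $1/3$, because the directions of $w-y$ and $z-y$ are both within $1/2$ of $e$. So $\nu(Z)\le3\delta$, and (4.11) follows.

Given $\Gamma>0$, set
$$J=\sup_{x,y}\int\jp\sigma^{-1/2}\exp\left(\Gamma(\kappa_1^2+\kappa_2^2-\kappa(x,y)^2)\right)d\nu(z).$$
If $D$ is large in terms of $\Gamma,\Sigma,M$, then by (4.10) the exponent is at most $1-2\Gamma\kappa_1\kappa_2$ for $\sigma\le\Sigma$. By (4.11),
$$J\le3\left(8\delta+Me^{-2\Gamma\delta^2}\right)+M\Sigma^{-1/2}e^{8\Gamma M^2}.$$
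Choosing $\delta,\Gamma,\Sigma,D$ in this order, we can make $J$ as small as we wish. We also take $D\ge\Gamma M^2$.

Fix $\theta_*\in(0,1)$ and $0<\varepsilon\le\theta_*/4$. Put $\Phi=\exp(\Gamma\kappa^2+\varepsilon r)$ and $b(\theta)=\theta^{-1/2}(1-\theta)^{-1/2}$. With $\Lambda\ge1$ to be chosen, define for $\theta_*\le\theta_0<1$
$$N(\theta_0)=\sup_{\theta_0\le\theta<1}\ \sup_{x\ne y}\ e^{-\Lambda(1-\theta)}\Phi(x,y)^{-1}\left(r^{1/2}|f|+|f'|/b(\theta)\right).$$
By the a priori bound $N$ is finite and continuous. By (2.1) its limit as $\theta_0\to1$ is at most an absolute constant $C_0$.

Suppose that $N(\theta_0)\le K$, where $K\ge1$. Moving $x$ and $y$ by at most $5$ changes $\Phi$ by a bounded factor. Also $e^{\varepsilon\sigma}\le e^{\theta\sigma/4}$ and $\jp\sigma^{1/2}e^{-\theta\sigma/2}\lesssim b(\theta)$. So for $\theta\ge\theta_0$, (4.5) gives, with an absolute constant,
$$|Q|\lesssim Ke^{\Lambda(1-\theta)}\Phi\left(\jp r^{1/2}+b\right)+K^2e^{2\Lambda}e^{\varepsilon r}\,b\int e^{-\theta\sigma/4}\jp{\sigma+r}^{1/2}e^{\Gamma(\kappa_1^2+\kappa_2^2)}d\nu.$$
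We insert this in (4.8) and (4.9), and use the elementary inequality
$$\int_\theta^1e^{-L(\tau-\theta)/8}b(\tau)d\tau\lesssim\jp L^{-1/2},\qquad L\ge0,\quad0\le\theta<1.$$
The first term contributes $O(\Lambda^{-1/2}K)$ to $N(\theta_0)$. For the second one we have
$$\int_\theta^1e^{-2r(\tau-\theta)-\tau\sigma/4}\jp{\sigma+r}^{1/2}b(\tau)d\tau\lesssim e^{-\theta\sigma/4}\lesssim b(\theta)\jp\sigma^{-1/2},$$
$$\int_0^1\min(\tau,1/r)e^{-\tau\sigma/4}\jp{\sigma+r}^{1/2}b(\tau)d\tau\lesssim r^{-1/2}\int_0^1e^{-\tau\sigma/8}b(\tau)d\tau\lesssim r^{-1/2}\jp\sigma^{-1/2}.$$
Consequently
$$N(\theta_0)\le C_1\left(1+\Lambda^{-1/2}K+e^{2\Lambda}K^2J\right)$$
with an absolute constant $C_1\ge\max(C_0,1)$. Take $K=8C_1$ and $\Lambda=64C_1^2$, and then make $J$ so small that the right-hand side is at most $K/2$. By continuity, $N(\theta_*)\le K$. Letting $\varepsilon$ and then $\theta_*$ tend to zero, we obtain the lemma with $K_*=K\exp(\Lambda+4\Gamma M^2)$.
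\eproof

To pass to general fields we need a form of the absence of positive eigenvalues which is uniform on $\F$. It is proved in Section 6.

\begin{prop} Let $B_j\in\F$ and $u_j\in H^2_{loc}$. Suppose that $(G_j-1)u_j\to0$ and $|u_j|\to U$ in $L^2_{loc}$, with $U\in L^2(\R^2)$. Then $U=0$.
\end{prop}

\begin{lemma} Let $B,\widetilde B\in\F$. Suppose that $B-\widetilde B$ has integral zero and is supported in a disc of radius $D_1$. If $\widetilde B$ is $K$-good, then $B$ is $K_1$-good, with $K_1$ depending only on $M$, $D_1$, $K$.
\end{lemma}

{\it Proof.} The constants below depend only on $M,D_1,K$. Let the disc be centred at $0$. After a change of gauge, $A=\widetilde A$ for $|x|\ge D_1+1$. Let $\chi$ be a smooth function vanishing for $|x|\le D_1+2$ and equal to $1$ for $|x|\ge D_1+3$, and let $\Omega=\D(0,D_1+4)$. Then
$$\chi R=\widetilde R\left(\chi+[G,\chi]R\right).\eqno(4.12)$$
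We claim that
$$\|{\bf 1}_\Omega R(\lambda(\theta)){\bf 1}_\Omega\|_{L^2\to L^2}\lesssim1.\eqno(4.13)$$
Assume this, and put $\omega(r)=\jp r^{-1/2}e^{-\theta r}$. By (4.12) and the local estimates, $\|{\bf 1}_{\D(x,1)}R{\bf 1}_\Omega\|\lesssim\omega(|x|)$. The same argument applies at $-\bar\lambda$, and taking adjoints gives $\|{\bf 1}_\Omega R{\bf 1}_{\D(y,1)}\|\lesssim\omega(|y|)$. Using (4.12) again,
$$\gamma(x,y)\lesssim\omega(r)+\omega(|x|)\omega(|y|)\lesssim\omega(r).$$
By (4.1) and (2.1), this proves the lemma.

If (4.13) fails, there are pairs $B_j,\widetilde B_j$ as in the statement, numbers $\theta_j$, and functions $\phi_j\to0$ in $L^2$ supported in $\Omega$, such that $u_j=R_j(\lambda_j)\phi_j$ has norm $1$ in $L^2(\Omega)$. Here $\lambda_j=\lambda(\theta_j)$, and necessarily $\theta_j\to0$. By (4.12), $\chi u_j=\widetilde R_j(\lambda_j)g_j$, where $g_j$ is supported in $\Omega$ and bounded in $L^2$. Hence $u_j$ is bounded in $L^2_{loc}$, and $(G_j-1)u_j\to0$ in $L^2_{loc}$. By the local estimates $|u_j|$ is bounded in $H^1_{loc}$. So a subsequence converges in $L^2_{loc}$ to a function $U\ne0$. In view of Proposition 4.5, we reach a contradiction if we show that $U\in L^2$.

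First,
$${\rm Im}\jp{\chi u_j,g_j}={\rm Im}(\lambda_j^2)\|\chi u_j\|^2\le{\rm Im}(\lambda_j^2)\|u_j\|^2={\rm Im}\jp{u_j,\phi_j}\to0.$$
Fix $0<\eta<1/2$ and let $w_j=\widetilde R_j(\lambda(\eta))g_j$. By Lemma 4.3 the kernel of $\partial_\lambda\widetilde R_j$ is $O(\jp r^{1/2})$ for $\theta\le1/2$. So $|w_j-\chi u_j|\lesssim\eta\jp x^{1/2}$ for large $j$, and therefore
$$\eta\|w_j\|^2\le{\rm Im}\jp{w_j,g_j}\lesssim\eta+o(1).$$
It follows that $\|\chi U\|_{L^2(\D(0,t))}\lesssim1+\eta t^{3/2}$ for all $t\ge1$. Letting $\eta\to0$ we get $U\in L^2$.
\eproof

We can now finish the proof of Proposition 2.1. Let $B\in\F$, and take $D,\delta$ from Lemma 4.4. If $B$ has mass larger than $\delta/2$ on some disc of radius $D$, remove from it the piece $\phi B$, where $0\le\phi\le1$ is smooth, equals $1$ on this disc and is supported in its double. Repeat this with what is left. The process stops after at most $2M/\delta$ steps.

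Now replace the pieces, one at a time, by smooth functions of constant sign with the same integral. We take these supported in the concentric discs of radius $D_1>2D$, and bounded by $CD_1^{-2}$ times the mass of the piece. All the fields so obtained are in $\F$. If $CMD^2/D_1^2$ is small compared with $\delta$, the last one satisfies the hypothesis of Lemma 4.4. Applying Lemma 4.6 at most $2M/\delta$ times, we see that $B$ is $K$-good with $K=K(M)$. Proposition 2.1 then follows from Lemma 4.3.
\eproof

\section{Proof of Lemma 4.1}

All norms are taken on $\D$. Multiplying $u$ and $v$ by a cutoff equal to $1$ on the unit disc, we may assume that they have compact support in $\D$. By the local estimates, this changes $N(u)=\|u\|_2+\|Gu\|_2$ by at most a constant factor. If $m\ge1$, (4.3) is immediate from (4.2). So let $m\le1$.

Let $\varphi_\pm\ge0$ solve $-\Delta\varphi_\pm=B_\pm$ in $\D$ and vanish on $\partial\D$. The statement is gauge invariant, so we may take $A=\nabla^\perp(\varphi_--\varphi_+)$. By the bounds for the Green function of the disc, $\|\varphi_\pm\|_6\lesssim m$ and $\|\nabla\varphi_\pm\|_q\lesssim m$ for each $q<2$. Moreover
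$$\int|\nabla\varphi_\pm|^2e^{-2\varphi_\pm}=\frac12\int B_\pm\left(1-e^{-2\varphi_\pm}\right)\le\frac m2.$$
Hence the function $w=e^{-\varphi_+-\varphi_-}$ satisfies
$$\|Pw\|_2\lesssim m^{1/2},\qquad\|Pw\|_{3/2}+\|1-w\|_6\lesssim m.\eqno(5.1)$$
Let $u_0\in H^2\cap H_0^1$ solve $-\Delta u_0=Gu$, and put $E_u=Pu-\nabla u_0$. We claim that
$$\|E_u\|_2\lesssim m^{1/2}N(u),\qquad\|E_u\|_{3/2}\lesssim mN(u).\eqno(5.2)$$
Take $N(u)=1$, so that $\|Pu\|_2+\|u_0\|_\infty+\|\nabla u_0\|_6\lesssim1$. For $\xi\in H^1_0$ we have $\jp{Pu,P\xi}=\jp{\nabla u_0,\nabla\xi}$, whence
$$\jp{P(u-wu_0),P\xi}=\jp{\nabla u_0,iA\xi}-\jp{(w-1)\nabla u_0+u_0Pw,P\xi}.$$
By (2.1), $\|\xi\|_6\lesssim\|P\xi\|_2$. So by (5.1) the right-hand side is $O(m^{1/2}\|P\xi\|_2)$. The choice $\xi=u-wu_0$ gives $\|P(u-wu_0)\|_2\lesssim m^{1/2}$, and the first bound in (5.2) follows.

Next let $\xi\in C_0^\infty(\D)$ with $\|\nabla\xi\|_3=1$, so that $\|\xi\|_\infty\lesssim1$. From $\jp{Pu,P(w\xi)}=\jp{Gu,w\xi}$ we get
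$$\jp{E_u,\nabla\xi}=\jp{Gu,(w-1)\xi}-\jp{Pu,(w-1)\nabla\xi}-\jp{E_u+\nabla u_0,\xi Pw}=O(m).$$
Now $E_u=\nabla(u-u_0)-iAu$, and $\|Au\|_{3/2}\le\|A\|_{7/4}\|u\|_{21/2}\lesssim m$. Since $\Delta$ is an isomorphism from $W_0^{1,3/2}(\D)$ onto $W^{-1,3/2}(\D)$, the second bound in (5.2) follows.

Define $v_0$ and $E_v$ in the same way. Subtract from (4.2) the same identity for $u_0,v_0$ and the zero vector potential, whose left-hand side vanishes. The terms containing $T_Y$ contribute
$$\int\left(T_Y(E_u,\overline{\nabla v_0})+T_Y(\nabla u_0,\overline{E_v})+T_Y(E_u,\overline{E_v})\right)=O(mN(u)N(v))$$
by (5.2). Therefore
$$|I(Y;u,v)|\lesssim mN(u)N(v)+\int_{{\rm supp}\,Y}\left(|Gu||E_v|+|Gv||E_u|\right).$$
Both (4.3) and (4.4) now follow from (5.2) and H\"older's inequality.
\eproof

\section{Proof of Proposition 4.5}

We will derive the proposition from a Carleman estimate.

\begin{lemma} There are absolute constants $\beta,\varepsilon_0\in(0,1)$ and $L\ge1$ with the following property. For $S\ge L$ put
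$$k(s)=\beta\min\left((S/s)^\beta,(S/s)^2\right),\qquad F_0(s)=\int_0^sk(s')ds'.$$
Let $L\le t_1<t_2$. Let $A$ be smooth on ${\cal O}=\{t_1/2\le|x|\le2t_2\}$, with $\int_{\cal O}|B|\le\varepsilon_0$. Then there is a function $F$ with $F_0(0.9|x|)\le F(x)\le F_0(1.1|x|)$ such that, for all $u\in H^2$ supported in $\{t_1\le|x|\le t_2\}$,
$$\int\min(k,|x|^{-1})(1+k)^2e^{2F}|u|^2dx\lesssim\int k^{-1}e^{2F}|(G-1)u|^2dx.\eqno(6.1)$$
Here $k=k(|x|)$ and the constant is absolute.
\end{lemma}

Assuming this, we first prove the following statement. {\it Let $t_1\ge L$, and let $q-1$ be bounded with compact support. Suppose that on $\{|x|\ge t_1/2\}$ we have smooth vector potentials $A_j$ and functions $u_j$ with $(G_j-q)u_j\to0$ and $|u_j|\to U$ in $L^2_{loc}$, where $U\in L^2$. Suppose also that $\limsup_j\int|B_j|<\varepsilon_0$ on each compact subset of this region. Then $U=0$ for $|x|>3t_1$.}

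Apply (6.1) with $t_2=2t$ to $\chi u_j$, where $\chi$ equals $1$ for $2t_1\le|x|\le t$ and is supported in $\{t_1\le|x|\le2t\}$. As $S\to\infty$, $k$ tends to infinity uniformly on bounded sets. So for large $S$ the term containing $q-1$ is absorbed by the left-hand side. For fixed $S$, $F_0$ is bounded and $k^{-1}=O(|x|^2)$. By the local estimates, the contribution of the commutator $[G_j,\chi]$ from $t\le|x|\le2t$ is at most $C_S\int_{|x|>t/2}U^2$ in the limit $j\to\infty$. This tends to zero as $t\to\infty$. Only the commutator on $t_1\le|x|\le2t_1$ remains, and for each $t'>3t_1$ we obtain
$$e^{2F_0(2.7t_1)}\int_{3t_1<|x|<t'}U^2\le Ce^{2F_0(2.2t_1)},$$
with $C$ independent of large $S$. Letting $S\to\infty$ proves the statement.

In the situation of Proposition 4.5 we may assume that $|B_j|dx$ converges vaguely to a finite measure $\nu$. The statement, with $q=1$ and $t_1$ large, shows that $U$ has compact support.

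Next suppose that $U=0$ near $x_0$ and that $\nu(\overline{\D(x_0,12\delta)})<\varepsilon_0$. In complex notation, put $x=x_0+6L\delta/\zeta$, and pull back $u_j$ and the one-forms $A_j$. This multiplies the operator and the field by $|dx/d\zeta|^2$, so the mass of the field is preserved. We are in the situation of the statement, with $t_1=L$ and $q=|dx/d\zeta|^2$. Indeed, the pull-back of $U$ vanishes for large $|\zeta|$, so we may change $q$ to $1$ there. We conclude that $U=0$ on $\D(x_0,2\delta)$.

It follows that the largest open set on which $U$ vanishes can have boundary points only at the atoms of $\nu$ of mass at least $\varepsilon_0$. There are finitely many of these and their complement is connected. Hence $U=0$.
\eproof

{\it Proof of Lemma 6.1.} Take $L=\beta^{-2}$ and $\varepsilon_0=1/(10L^2)$, with $\beta$ small. The implicit constants below do not depend on $\beta$. Let $d\nu={\bf 1}_{\cal O}|B|dz$ and $h(x)=1/(1+k(|x|))$, and set
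$$d(x,z)=\left(L^2h(z)^2+|x-z|^2\right)^{1/2},\qquad\rho(x)=|x|+L^2\int(d(x,z)-d(0,z))d\nu(z).$$
Then $|\nabla\rho-x/|x||\le1/10$ and $|\rho-|x||\le|x|/10$. We take $F=F_0(\rho)$. Define
$$\omega_0=\min(k,|x|^{-1}),\qquad\omega_1=L^2\int\frac{L^2h(z)^2}{d(x,z)^3}\,d\nu(z),\qquad\omega=\omega_0+\omega_1.$$
The Hessian of $\rho$ satisfies
$$\rho''(\xi,\bar\xi)\ge|x|^{-3}|x^\perp\cdot\xi|^2+\omega_1|\xi|^2.\eqno(6.2)$$
Let $|x|\ge L$. If $|x-z|\le|x|/2$ then $h(z)\approx h(x)$, and otherwise $d\ge|x|/2$. In both cases $d\gtrsim Lh(x)$. Using $|\nabla_x^jd|\lesssim d^{1-j}$ and $|x|^{-3}\lesssim\beta\omega_0$, we deduce
$$|\rho''|+\omega\lesssim\frac1{Lh},\qquad|\nabla\omega|\lesssim\frac\omega{Lh},\qquad|\Delta^2\rho|\lesssim\frac{\beta\omega}{h^2},\qquad\nu(\D(x,10h))\lesssim\frac{h\omega_1}L.\eqno(6.3)$$
From now on $k$ and $k'$ are evaluated at $\rho$, which changes $k$ by a bounded factor. If $\rho\le S$, then $|k'|=\beta k/\rho$ and $\omega_0\approx1/|x|$. If $\rho\ge S$, then $|k'|=2k/\rho$ and $k\le\beta$. In both cases
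$$k|k'|+k'^2/k\lesssim\beta\omega_0h^{-2}.\eqno(6.4)$$

Put $v=e^Fu$, $w=e^F(G-1)u$, $Tv=2\nabla\rho\cdot Pv+(\Delta\rho)v$, $W=1+k^2|\nabla\rho|^2$, and ${\cal E}=\int\omega h^{-2}|v|^2$. Then
$$w=Gv-Wv+kTv+k'|\nabla\rho|^2v.$$
By (4.2) and integration by parts,
$${\rm Re}\jp{w,Tv}=\int\left(2\rho''(Pv,\overline{Pv})+k|Tv|^2+\left(\nabla\rho\cdot\nabla W-\tfrac12\Delta^2\rho\right)|v|^2\right)$$
$$+\,{\rm Re}\int k'|\nabla\rho|^2v\,\overline{Tv}+iI(\nabla\rho;v,v).\eqno(6.5)$$
Since $\rho$ is convex, $\nabla\rho\cdot\nabla W\ge-Ck|k'|$.

To estimate the last term in (6.5), note that it equals $iI(e^{2F}\nabla\rho;u,u)$. Cover the support of $u$ by discs $\D(c,h(c))$ whose triples have bounded overlap, and take a subordinate partition of unity. On each triple disc $F$ varies by $O(1)$. Rescale to unit size and apply (4.4) with $\phi=h(c)^2u$, bounding its $L^3$ norm by the local estimates. The contribution of the disc is then at most a constant times
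$$\nu(\D(c,2h))\,h^{-3}\|v\|^2_{L^2(\D(c,3h))}+h\|w\|^2_{L^2(\D(c,3h))}.$$
By the last bound in (6.3), and since $h\lesssim1/k$, summation gives
$$|I(\nabla\rho;v,v)|\lesssim L^{-1}{\cal E}+\int k^{-1}|w|^2.$$
Combining this with (6.3)--(6.5) and the Cauchy--Schwarz inequality, we obtain
$$\int\left(\rho''(Pv,\overline{Pv})+k|Tv|^2\right)\lesssim\beta{\cal E}+\int k^{-1}|w|^2.$$
The directions of $x^\perp$ and $\nabla\rho$ are uniformly transversal, and $2|\nabla\rho\cdot Pv|\le|Tv|+C|v|/(Lh)$. Hence by (6.2),
$$\int\omega|Pv|^2\lesssim\beta{\cal E}+\int k^{-1}|w|^2.\eqno(6.6)$$
On the other hand,
$${\rm Re}\jp{w,\omega v}=\int\left(\omega|Pv|^2+{\rm Re}\,\bar v\,\nabla\omega\cdot Pv-(\omega W+\nabla\omega\cdot\nabla F)|v|^2\right).$$
As $W\approx h^{-2}$ and $\omega h^2\lesssim1/k$, this and (6.3) give
$${\cal E}\lesssim\int\omega|Pv|^2+L^{-1}{\cal E}+\int k^{-1}|w|^2.$$
Inserting (6.6) and taking $\beta$ small, we get ${\cal E}\lesssim\int k^{-1}|w|^2$, which implies (6.1).
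\eproof

\end{document}
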